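\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\hP}{\widehat P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The front of branching random walks in random environment:\\
Bramson's law and its breakdown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_n$ be the maximal first coordinate of a branching random walk on $\Z^d$ whose offspring
distributions are i.i.d.\ in time and space. We show that the front undergoes a phase transition,
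governed by a directed polymer with drift. If the partition function of this polymer is bounded in
$L^p$ for some $p>1+2/d$, then $M_n=vn-\frac{3}{2\theta}\log n+O(1)$, and the quenched law of $M_n$
is asymptotically a discretized Gumbel law shifted by the derivative martingale. If the polymer has
negative free energy, then $M_n$ does not stay within $O(\log n)$ of any linear function.
When the strength of the disorder is varied, these two cases cover every value except one critical point.
\end{abstract}

\section{Introduction}

For $x\in\mathbb R^d$, $x_1$ is the first coordinate and $|x|$ the $\ell^1$-norm. The letters $c,C$
stand for positive constants which may change from line to line, and $f\lesssim g$ means $f\le Cg$.

Branching random walks in time--space random environment (BRWRE) go back to \cite{BGK}. The bulk of
the population obeys a central limit theorem. This was shown under an $L^2$ condition by Yoshida
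\cite{Y} (in probability) and Nakashima \cite{N} (almost surely), and in probability throughout the
regular growth phase in \cite{HNY}. About the edge of the population we know only of results at the
linear scale, such as the local growth rates of Comets and Yoshida \cite{CY11}.

Without environment, the edge is understood precisely. The maximum lags behind its linear speed by
Bramson's logarithmic term \cite{Br,ABR,HS}, and its fluctuations are Gumbel with a random shift
\cite{LS,Ai,BDZ,Ma}. The Gumbel picture survives in a periodic medium \cite{LTZ}. An environment
depending only on time \cite{MM}, or only on a one-dimensional space variable \cite{CD}, gives the
maximum Gaussian fluctuations of order $\sqrt n$.

We show that a time--space environment allows both survival and destruction of the classical picture,
and we locate the transition. To our knowledge, neither the logarithmic correction nor tightness was
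known for BRWRE, even under an $L^2$ condition. The difficulty is that the branching property fails:
unrelated particles are correlated whenever their descendants can meet, and beyond the $L^2$ region
these correlations cannot be controlled by second moments.

\subsection{Branching random walks in random environment}

The model is that of \cite{N}.

$\bullet$ \emph{Environment.} Every site $(t,x)$, $t\ge0$, $x\in\Z^d$, carries a probability
distribution $q_{t,x}$ on the integers. These are i.i.d.\ under $Q$. Put
$m_{t,x}=\sum_jjq_{t,x}(j)$, $\bar q=Q[q_{t,x}]$ and $m=Q[m_{t,x}]$.

$\bullet$ \emph{Particles.} We start with one particle at $(0,0)$. A particle at $(t,x)$ jumps to a
uniformly chosen neighbor of $x$, where at time $t+1$ it is replaced by $j$ children with probability
$q_{t,x}(j)$. These choices are made by independent uniform variables, attached to the pairs
(site, genealogical label).

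Write $P^q$ for the quenched law and $P=\int Q(dq)P^q$. The $\sigma$-field $\cF_t$ is generated by the
particles up to time $t$ and the environment before time $t$. A particle $u$ has generation $|u|$
and position $X(u)$, and its \emph{line} is the path of its ancestors. We study
\[
M_n=\max_{|u|=n}X_1(u).
\]
Throughout we assume that, for some $K<\infty$,
\begin{equation}\label{ass}
q_{t,x}\text{ is supported on }\{1,\dots,K\},\qquad 1<m<2d .
\end{equation}

\subsection{Properties}

Let $\psi(s)=\log m+\log\frac{\cosh s+d-1}{d}$. The function $s\psi'(s)-\psi(s)$ increases from
$-\log m$ to $\log(2d/m)$ on $[0,\infty)$, so it has a unique zero $\theta>0$. Set
\[
v=\frac{\psi(\theta)}{\theta}=\min_{s>0}\frac{\psi(s)}{s}\in(0,1),\qquad
\mu_n=vn-\frac3{2\theta}\log n,\qquad V(t,x)=\theta(vt-x_1),
\]
and $V(u)=V(|u|,X(u))$. Let $(S_t,\bP)$ be the random walk which makes the unit step $e$ with
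probability $\frac m{2d}e^{\theta(e_1-v)}$. Then $V_t=V(t,S_t)$ is a centered random walk. With
$\xi_{t,x}=m_{t,x}/m$, define for a path functional $F$
\[
\zeta_t=\prod_{s=0}^{t-1}\xi_{s,S_s},\qquad W_t(F)=\bE[\zeta_tF],\qquad W_t=W_t(1).
\]
Events are identified with their indicators. Multiplying the mean numbers of children along a path
gives the many-to-one formula
\begin{equation}\label{mto}
E^q\Big[\sum_{|u|=t}e^{-V(u)}F(\text{line of }u)\Big]=W_t(F),\qquad Q[W_t(F)]=\bE[F].
\end{equation}

For $z\ge0$ let $\tau$ be the first time at which $z+V_t<0$, and put $R(z)=z-\bE[z+V_\tau]$. Then
$z<R(z)\le z+C$, and $R(z+V_t)\one_{\{\tau>t\}}$ is a martingale. For $b\ge1$ let
\[
D_n=\sum_{|u|=n}V(u)e^{-V(u)},\qquad
D_n^b=\sum_{|u|=n}R(V(u)+b)\,e^{-V(u)}\one\{V\ge-b\text{ on the line of }u\},
\]
and let $E_b$ be the event that $V(u)\ge-b$ for every particle $u$.

\begin{proposition}\label{der}
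Almost surely, $D_n\to D\in[0,\infty)$ and $D_n^b\to D^b\le D$, with equality on $E_b$. Moreover
$P(E_b^c)\le e^{-b}$ and $P(D>0)\in\{0,1\}$.
\end{proposition}

\begin{proof}
By \eqref{mto}, $\Sigma_n=\sum_{|u|=n}e^{-V(u)}$ and $D^b_n$ are nonnegative $\cF_n$-martingales.
Doob's inequality gives $P(E_b^c)\le e^{-b}$. Since
$E[\Sigma_n;E_b]\le\bP(\min_{t\le n}V_t\ge-b)\to0$, we have $\Sigma_n\to0$ a.s. Hence
$\min_{|u|=n}V(u)\to\infty$, and $D_n^b-D_n\to0$ on $E_b$. This gives the limits and $D^b\le D$.

Let $\pi_{t,x}$ be the quenched probability that $D=0$ for the system started from one particle at
$(t,x)$. As $\Sigma_n\to0$, we have $D=\sum_{|u|=1}e^{-V(u)}D^{(u)}$, where $D^{(u)}$ is the limit for
the descendants of $u$. Therefore
\[
\pi_{0,0}=\frac1{2d}\sum_{|e|=1}\sum_jq_{0,0}(j)\,\pi_{1,e}^{\,j}.
\]
Averaging gives $Q[\pi_{0,0}]=\sum_j\bar q(j)Q[\pi_{0,0}^j]$, so $\pi_{0,0}\in\{0,1\}$ by \eqref{ass}.
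The display then forces $\pi_{0,0}=\pi_{1,e}$ a.s.\ for each $e$. Thus $\pi_{0,0}$ is a tail variable,
and is constant.
\end{proof}

Our first main result is the analogue for BRWRE of the theorems of Bramson, Lalley--Sellke and
A\"id\'ekon.

\begin{theorem}\label{weak}
Suppose that $d\ge3$ and
\begin{equation}\label{Lp}
\sup_tQ[W_t^p]<\infty\quad\text{for some }p>1+2/d .
\end{equation}
Then $D>0$ a.s. Let $\varphi:\Z\to[0,1]$ vanish on the negative integers, with $\varphi\not\equiv0$.
There is $c_\varphi\in(0,\infty)$ such that, for all integers $y_n=\mu_n+O(1)$,
\begin{equation}\label{main}
E^q\Big[\prod_{|u|=n}\big(1-\varphi(X_1(u)-y_n)\big)\Big]
-E^q\Big[\exp\big(-c_\varphi De^{-\theta(y_n-\mu_n)}\big)\Big]\longrightarrow0
\quad\text{in $Q$-probability}.
\end{equation}
In particular, $M_n-\mu_n$ is tight under $P$, and for a constant $c_*\in(0,\infty)$,
\[
P^q(M_n<y_n)-E^q\big[\exp(-c_*De^{-\theta(y_n-\mu_n)})\big]\longrightarrow0
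\quad\text{in $Q$-probability}.
\]
\end{theorem}

Taking $\varphi=1-e^{-f}$ in \eqref{main} gives the Laplace functional of the whole extremal process.
The dependence on $y_n-\mu_n$ cannot be removed, because $M_n$ is an integer.

The limit $\mathfrak f=\lim_t\frac1t\log W_t\le0$ exists a.s.\ and is deterministic \cite{CSY}. If
$\mathfrak f<0$, Markov's inequality shows that the front is slower than $v$. One might still expect
a logarithmic correction to a smaller speed. Our second main result rules this out.

\begin{theorem}\label{strong}
Let $d\ge1$ and suppose that $\mathfrak f<0$. Then there is no $w\in\mathbb R$ for which
$\big((M_n-wn)/\log n\big)_{n\ge2}$ is tight under $P$.
\end{theorem}

\begin{remark}
We use A\"id\'ekon's barrier \cite{Ai} and the spine decomposition, which was applied to BRWRE in
\cite{HNY}. The branching property is replaced by a Stein--Chen coupling. Its error comes from
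particles that meet the spine, and is controlled by $L^p$ ballot estimates for the polymer. The proof
of Theorem \ref{strong} uses repeated attempts at an atypical fluctuation. This device is inspired by
the work of Junk and Lacoin \cite{JL1,JL2}.
\end{remark}

\subsection{Relation to directed polymers in random environment}

The martingale $W_t$ is the normalized partition function of the directed polymer with reference walk
$S$ and weights $\xi$. One speaks of \emph{weak disorder} if $\lim W_t>0$ a.s., and of \emph{strong
disorder} otherwise. Let $G=\sum_{t\ge1}\bP^{\otimes2}(S_t=S'_t)$, which is finite exactly when
$d\ge3$. If $G\operatorname{Var}\xi<1$, then $W_t$ is bounded in $L^2$. We quote two results of Junk
and Lacoin, valid for reference walks with bounded steps.
\begin{enumerate}
\item[(a)] Weak disorder implies $\sup_tQ[W_t^p]<\infty$ for every $p<1+2/d$
\cite[Corollaries 2.8 and 2.20]{JL1}.
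\item[(b)] If strong disorder holds and $G\operatorname{Var}\xi>1$, then $\mathfrak f<0$. If $G=\infty$
and $\xi$ is not constant, strong disorder holds \cite[Section 2]{JL2}.
\end{enumerate}
By (b), Theorem \ref{strong} applies in $d=1,2$ whenever $m_{t,x}$ is not constant.

For $d\ge3$, we vary the strength of the disorder through
\[
q^\lambda_{t,x}=\lambda q_{t,x}+(1-\lambda)\bar q,\qquad 0\le\lambda\le1 .
\]
This leaves $m$, $\theta$, $v$ and $\mu_n$ unchanged. Let $\lambda_c$ be the supremum of the $\lambda$
for which weak disorder holds. The $L^2$ criterion gives $\lambda_c>0$. The fractional moment criterion
of \cite{CSY} gives $\lambda_c<1$ if $Q[\xi\log\xi]>\log 2d$.

\begin{theorem}\label{sharp}
Let $d\ge3$. The conclusion of Theorem \ref{weak} holds for $\lambda<\lambda_c$, and that of Theorem
\ref{strong} holds for $\lambda>\lambda_c$.
\end{theorem}

\begin{proof}
The weights for $q^\lambda$ are $1+\lambda\eta$, where $\eta=\xi-1$. We may assume $\eta\not\equiv0$. If
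$\lambda>\lambda_c$, then $\lambda^2G\operatorname{Var}\eta>1$, since otherwise all smaller parameters
would satisfy the $L^2$ criterion. So (b) gives $\mathfrak f<0$.

If $\lambda<\lambda_c$, choose $\lambda'>\lambda$ with weak disorder. We claim that there are
$p<1+2/d<p'$ with
\[
\|\alpha+\beta\lambda\eta\|_{p'}\le\|\alpha+\beta\lambda'\eta\|_p\qquad\text{for all real }\alpha,\beta .
\]
For $p=p'=1+2/d$ the inequality is strict when $\beta\ne0$, by strict convexity. Near $\beta=0$ we have
$\|1+r\eta\|_p=1+\frac{p-1}2r^2\operatorname{Var}\eta+O(r^3)$, locally uniformly in $p$. The claim
follows by compactness of the unit circle. By Minkowski's inequality, this hypercontractive bound
extends to multilinear polynomials in independent copies of $\eta$. Hence
$\|W_t^\lambda\|_{p'}\le\|W_t^{\lambda'}\|_p$, and (a) gives \eqref{Lp}.
\end{proof}

We do not settle the case $\lambda=\lambda_c$, and we do not identify the order of the fluctuations of
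$M_n$ for $\lambda>\lambda_c$.

\section{Proof of Theorem \ref{weak}}

Fix $1+2/d<p<p'\le2$ with $\sup_t\|W_t\|_{p'}<\infty$, where norms refer to $Q$. Put $\gamma=p-1$, so
that
\[
\gamma<1,\qquad d\gamma/2>1 .
\]

\subsection{Preparation}

We need three classical facts about $V$, which also hold for $-V$. Under $\bP_z$ the walk $V$ starts
from $z\ge0$. For $r/8\le r_1\le7r/8$ and $a'\in\mathbb R$, let $\mathcal B$ be the event that $V\ge0$
on $[0,r_1]$ and $V\ge a'$ on $(r_1,r]$. Uniformly in all parameters, with $h\ge0$,
\begin{align}
\bP_z(V\ge0\text{ on }[0,r])&\lesssim(1+z)(1+r)^{-1/2},\label{b1}\\
\bP_z(\mathcal B,\ V_r-a'\in[h,h+1])&\lesssim(1+z)(1+h)(1+r)^{-3/2}.\label{b2}
\end{align}
Let $\bar R$ be the analogue of $R$ for $-V$. If $z,h\ge0$ are fixed, $r_1=r/2+O(1)$, $a'=O(\log r)$
and $a'+h\in z+\theta(vr-\Z)$, then
\begin{equation}\label{b3}
\bP_z(\mathcal B,\ V_r=a'+h)=(C_*+o(1))\,R(z)\bar R(h)\,r^{-3/2},
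\end{equation}
where $C_*>0$ depends only on the walk.

For \eqref{b1} see \cite{Ko}. To get \eqref{b2}, apply \eqref{b1} to the first $r/8$ steps and to the
last $r/8$ steps read backwards, and use the local limit theorem in between. Formula \eqref{b3} is the
lattice form of \cite[Lemma 2.3]{Ai}, and follows by cutting time into thirds. The two outer pieces
survive with probabilities asymptotic to constant multiples of $R(z)r^{-1/2}$ and $\bar R(h)r^{-1/2}$,
and their rescaled endpoints then converge to Rayleigh variables \cite{Ko,Bo}. For the middle piece,
$\sqrt r$ times the transition probability above the barrier is bounded. It converges, locally
uniformly, to a multiple of the killed Brownian kernel, by the local limit theorem and the invariance
principle for bridges \cite{Li}. The shift $a'$ is negligible on the scale $\sqrt r$.

We now transfer such bounds to the polymer. Let $\bar S_t=S_t-\bE S_t$ and
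$\delta_k=\sup_{t\ge k}\|W_t-W_k\|_p$, so that $\delta_k\to0$. The next lemma is in the spirit of
\cite{CY06,La}.

\begin{lemma}
If $0\le F\le1$ depends on the first $t\ge k$ steps, and $\rho\ge0$, then
\begin{align}
\|W_t(F)\|_p&\le C\sup\bE[F\mid S_0,\dots,S_k]+\delta_k,\label{hom}\\
\|W_t(|\bar S_t|\ge\rho\sqrt t)\|_p&\le Ce^{-c\rho^2}.\label{gauss}
\end{align}
\end{lemma}

\begin{proof}
Condition on the environment before time $k$. Let $A$ and $A'$ be the conditionally centered versions of
$W_t(F)$ and $W_t(1-F)$. Both are nondecreasing functions of independent variables. By convexity and
Harris' inequality,
\[
Q|A+A'|^p\ge Q|A|^p+p\,Q[|A|^{p-1}\operatorname{sgn}(A)A']\ge Q|A|^p .
\]
Since $A+A'=W_t-W_k$, we get $\|A\|_p\le\delta_k$. The conditional mean of $W_t(F)$ is at most
$W_k\sup\bE[F\mid S_0,\dots,S_k]$, which proves \eqref{hom}. For \eqref{gauss}, interpolate between
$L^1$ and $L^{p'}$ and use Hoeffding's inequality.
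\end{proof}

For the symmetric walk, sharper forms of part (i) below are in \cite{Ju,JL3}.

\begin{lemma}\label{two}
For every $\eps>0$, uniformly in $t\ge1$ and $h\ge0$, and for both signs,
\[
\text{\rm(i)}\ \sup_x\|W_t(S_t=x)\|_p\lesssim t^{-d/2+\eps},\qquad
\text{\rm(ii)}\ \|W_t(h\pm V\ge0\text{ on }[0,t])\|_p\lesssim(1+h)t^{-1/2+\eps}.
\]
\end{lemma}

\begin{proof}
Let $\alpha=d/2$ in (i) and $\alpha=1/2$ in (ii). We construct $A(t)$ dominating the left side, such that
for every large integer $J$,
\begin{equation}\label{rec}
A(T+t)\le C_1J^{-\alpha}A(t)\qquad\text{for }t\ge t_0(J),\ Jt\le T\le2Jt,
\end{equation}
with $C_1$ independent of $J$. Every large integer $r$ has the form $T+t$ with
$t=\lfloor r/(J+1)\rfloor$. Choosing $J$ with $C_1J^{-\alpha}\le(J+1)^{-\alpha+\eps}$ and iterating
\eqref{rec} then proves the lemma.

(i) Let $\chi(z)=(1+|z|)^{-d-1}$ and
\[
A(t)=\sup_x\frac{\|W_t(S_t=x)\|_p}{\chi((x-\bE S_t)/\sqrt t)} .
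\]
Put $\bar x=x-\bE S_{T+t}$ and $z=\bar x/\sqrt T$. Minkowski's inequality, conditionally on the
environment before time $T$, gives
\[
\|W_{T+t}(S_{T+t}=x)\|_p\le A(t)\,\big\|W_T\big(\chi((\bar x-\bar S_T)/\sqrt t)\big)\big\|_p .
\]
It suffices to bound the last norm by $CJ^{-d/2}\chi(z)$. Splitting according to whether
$|\bar S_T|\le|\bar x|/2$ and using \eqref{gauss}, we bound it by
$C(\sqrt J|z|)^{-d-1}+Ce^{-c|z|^2}$. This is enough when $|z|\ge\rho(J)$, for a large $\rho(J)$.

For $|z|\le\rho(J)$, use \eqref{hom} and the central limit theorem, letting $t\to\infty$ and then
$k\to\infty$. Up to an error which vanishes uniformly, the norm is at most
$C\,\mathbb E\chi(\sqrt J(z-\mathcal N))$, where $\mathcal N$ is a nondegenerate Gaussian vector. Since
$\chi$ is integrable, this is at most $CJ^{-d/2}\chi(z)$.

(ii) The two signs are treated alike. Let $\mathcal C_t(h)=\{h+V\ge0\text{ on }[0,t]\}$ and
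\[
A(t)=\big\|W_t\big(\one_{\mathcal C_t(h)}(1+(h+V_t)/\sqrt t)\big)\big\|_p .
\]
For bounded $t$ this is at most $C(1+h)$. Conditioning on the environment before time $t$, we see that
\eqref{rec} follows from
\begin{equation}\label{step}
\big\|W_T\big(\one_{\mathcal C_T(h')}(1+(h'+V_T)/\sqrt T)\big)\big\|_p
\le C_1J^{-1/2}(1+h'/\sqrt t),\qquad h'\ge0 .
\end{equation}
If $h'\ge\sqrt T$, the left side is at most $Ch'/\sqrt T$ by \eqref{gauss}, which is enough.

If $h'\le\sqrt T$, truncate at $|V_T|\le\rho\sqrt T$ and use \eqref{hom} and \eqref{gauss}. By optional
stopping, $\bE[h'+V_T;\mathcal C_T(h')]\le h'+C$. Together with \eqref{b1}, this bounds the left side of
\eqref{step}, for $T\ge2k$, by
\[
C(1+k+h')/\sqrt T+(\rho+2)\delta_k+Ce^{-c\rho^2}.
\]
Choose $\rho$, then $k$, then $t_0$ large in terms of $J$.
\end{proof}

\begin{lemma}\label{ballot}
For every $\eps>0$, uniformly in $r,h,h'\ge0$,
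\begin{align}
\|W_r(\mathcal C_r(h),\,S_r=x)\|_p&\lesssim(1+h)(1+h')(1+r)^{-1-d/2+\eps}
\quad\text{if }h+V(r,x)=h',\label{pp}\\
\|W_r(\mathcal C_r(h),\,h+V_r\le h')\|_p&\lesssim(1+h)(1+h')^2(1+r)^{-3/2+\eps}.\label{pl}
\end{align}
\end{lemma}

\begin{proof}
Cut time into thirds and drop the constraint in the middle one. Apply Minkowski's inequality
conditionally on the environment in the outer thirds. The left side of \eqref{pp} is then at most a
product of three norms. The middle one is bounded by Lemma \ref{two}(i), and the first by Lemma
\ref{two}(ii). The last belongs to a polymer run backwards from $(r,x)$. After a spatial reflection,
this is a copy of the forward polymer with $V$ replaced by $-V$, except that the weight of the final
site replaces that of the initial site. That changes it by a factor at most $K$, so Lemma
\ref{two}(ii) applies again.

For \eqref{pl}, sum \eqref{pp} over the admissible endpoints with $|x-\bE S_r|\le(1+r)^{1/2+\eps}$. Their
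number is at most $C(1+h')(1+r)^{(d-1)(1/2+\eps)}$. Bound the remainder by \eqref{gauss}, and rename
$\eps$.
\end{proof}

Finally we recall the spine. Given a path $S=(S_0,\dots,S_n)$, let $P^S$ be the following law. At the
sites $(t,S_t)$, $t<n$, the law of the environment is biased by $\xi_{t,S_t}$. A distinguished particle,
the \emph{spine}, follows $S$ and has a size-biased number of children, one of which is chosen uniformly
to continue the spine. Everything else behaves as under $P$. For every nonnegative functional $H$ of
the system and of one particle,
\begin{equation}\label{spine}
E\Big[\sum_{|u|=n}H(u)\Big]=\bE\big[e^{V_n}E^S[H(\text{spine})]\big].
\end{equation}
Indeed, at each step of a given line, the weight of the environment $q$, the jump $e$ and $j$ children is
\[
Q(dq)\,\frac{q(j)}{2d}
=e^{\theta(v-e_1)}\,\bP(S_1=e)\cdot Q(dq)\frac{m(q)}m\cdot\frac{jq(j)}{m(q)}\cdot\frac1j ,
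\]
where $m(q)$ is the mean of $q$.

\subsection{Some propositions}

Fix $\varphi$ and $(y_n)$, and put
\[
a=\theta(vn-y_n),\qquad \omega=e^{-\theta(y_n-\mu_n)}=e^an^{-3/2},\qquad A_0=\sup_n|\log\omega|<\infty .
\]
Thus $X_1(u)\ge y_n$ means $V(u)\le a$ in generation $n$. Mark each particle $u$ of generation $n$
independently with probability $\varphi(X_1(u)-y_n)$. The first term of \eqref{main} is the quenched
probability that no particle is marked.

Fix $b\ge1$. A path is \emph{admissible} if $V_t\ge-b$ at its times $t\le n/2$, and $V_t\ge a-b$ at its
times $t>n/2$. Let $\cA$ be the set of admissible paths up to time $n$ with $V_n\le a$. A \emph{winner} is
a marked particle whose line is in $\cA$. The first proposition uses only first moments and follows
\cite[Section 3]{Ai}.

\begin{proposition}\label{barrier}
With $C$ depending only on the model,
\[
\limsup_n P\big(\exists\,|u|=n:\ V(u)\le a,\ \text{the line of $u$ is not in }\cA\big)
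\le e^{-b}+Cb^3e^{-b/4}\sup_n\omega .
\]
For large $n$, the expected number of particles with line in $\cA$ is at most $Cb^3\omega$.
\end{proposition}

\begin{proof}
The second claim follows from \eqref{mto} and \eqref{b2}. For the first we may work on $E_b$. Suppose
that the minimum of $V$ over $(n/2,n]$ on the line of $u$ is attained at time $n-j$ and lies in
$[a-i-1,a-i)$, where $i$ is an integer with $b-1\le i\le a+b$. We use \eqref{mto} and \eqref{b2}.

Let $j\le n/4$. The expected number of possible ancestors at time $n-j$ is at most $Cb\,\omega e^{-i}$.
The expected number of such $u$ is at most $Cb\,\omega(1+i)^2(1+j)^{-3/2}$. Use the first bound for
$j<e^{i/2}$ and the second for $j\ge e^{i/2}$. The sum over $j$ is at most
$Cb\,\omega(1+i)^2e^{-i/4}$, and summing over $i$ gives the stated bound.

For $j>n/4$, apply \eqref{b2} before and after time $n-j$. The total contribution is
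$O(ne^an^{-3}(\log n)^C)=o(1)$.
\end{proof}

For the rest of this subsection, constants may depend on $b$ and $A_0$. Define the finite measure
\[
\hP[H]=E\Big[\sum_{u\text{ winner}}H(u)\Big].
\]
By \eqref{spine}, $\hP$ is obtained by giving $S$ the measure
$e^{V_n}\varphi(S_{n,1}-y_n)\one_\cA\,d\bP\le e^a\one_\cA\,d\bP$, running $P^S$, and marking the spine.
Its total mass is bounded.

Let $N_s$ be the number of winners descending from the siblings of the spine in generation $s$, a
particle being counted as its own descendant. There are fewer than $K$ such siblings, all at $(s,S_s)$.
For $s\le t<n$, let $N_{s,t}$ count those of these winners whose line visits
$\{(r,S_r):r<n\}$ for the last time at time $t$. The following estimate is where $p>1+2/d$ is used.

\begin{proposition}\label{sib}
There is $\delta>0$ such that, for all $k\ge0$ and all large $n$,
\begin{align}
\hP[N_s^\gamma]&\lesssim(1+n-s)^{-3/2}&&(3n/4<s\le n),\label{s1}\\
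\hP[N_s^\gamma]&\lesssim n^{-5/4}&&(n/8<s\le3n/4),\label{s2}\\
\sum_{1\le s\le n/8}\ \sum_{\max(s,k)\le t<n}\hP[N_{s,t}^\gamma]&\lesssim(1+k)^{-\delta}+n^{-\delta}.
\label{s3}
\end{align}
\end{proposition}

\begin{proof}
Let $\nu_s(x)=\bP(S\text{ admissible up to time }s,\ S_s=x)$. Write $W_{s,x}(\cA)$ for the partition
function from $(s,x)$ to time $n$, restricted to admissible paths with $V_n\le a$.

Given $S$ and the environment, the mean of $N_s$ is at most $Ke^{a-V_s}W_{s,S_s}(\cA)$. Apply Jensen's
inequality to $x\mapsto x^\gamma$. Summing over the spine after time $s$, with its biased environment,
produces one more factor $W_{s,x}(\cA)$. Hence
\begin{equation}\label{tot}
\hP[N_s^\gamma]\lesssim e^a\sum_x\nu_s(x)\,e^{\gamma(a-V(s,x))}\,\|W_{s,x}(\cA)\|_p^p .
\end{equation}

Let $s>3n/4$ and $h=V(s,x)-a+b\ge0$. By \eqref{b2}, the $\nu_s$-mass of a unit interval of heights near
$h$ is at most $C(1+h)n^{-3/2}$. By \eqref{pl}, $\|W_{s,x}(\cA)\|_p\lesssim(1+h)(1+n-s)^{-3/2+\eps}$.
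The factor $e^{-\gamma h}$ makes the sum converge, and \eqref{s1} follows because $p>1$.

From now on, $h=V(s,x)+b$ is the height above the lower barrier. By \eqref{b2},
\begin{equation}\label{nu}
\sum_x\nu_s(x)\,e^{-\gamma V(s,x)}(1+h)^{3p}\lesssim(1+s)^{-3/2}.
\end{equation}
For $n/8<s\le3n/4$, \eqref{pl} gives $\|W_{s,x}(\cA)\|_p\lesssim(1+h)n^{-3/2+2\eps}$. So \eqref{tot} is
at most $Cn^{-3/2+2p\eps}$, which proves \eqref{s2}.

Now let $s\le n/8$. Write $W^+(s,x;t,x')$ for the point-to-point partition function over admissible
paths, and $B(t,x')$ for the probability that the walk from $(t,x')$ is admissible and ends with
$V_n\le a$. The quenched mean number of admissible descendants at $(t,S_t)$ of a particle at $(s,S_s)$
is $e^{V_t-V_s}W^+(s,S_s;t,S_t)$. A line counted by $N_{s,t}$ then uses the weight at $(t,S_t)$, which is
bounded, and afterwards only unbiased sites. So, given $S$ and the environment before time $t$, the mean
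of $N_{s,t}$ is at most
\[
K^2e^{a-V_s}\,W^+(s,S_s;t,S_t)\,B(t,S_t).
\]
Use Jensen's inequality and sum over the spine. Its part between $s$ and $t$ produces one more factor
$W^+$, and its part after $t$ one more factor $B$. Therefore
\begin{equation}\label{col}
\hP[N_{s,t}^\gamma]\lesssim\sum_x\nu_s(x)e^{-\gamma V(s,x)}\,U,\qquad
U=\sum_{x'}\|W^+(s,x;t,x')\|_p^p\,\big(e^aB(t,x')\big)^p .
\end{equation}
Put $r=t-s$ and $h'=V(t,x')+b$. Call $x'$ \emph{far} if $|x'-x-\bE S_r|>(1+r)^{1/2+\eps}$. Since
$\sum z_i^p\le(\sum z_i)^p$ for $z_i\ge0$, \eqref{gauss} shows that the sum of $\|W^+\|_p^p$ over far
sites is at most $C\exp(-cr^{2\eps})$.

\emph{Case $t\le n/4$.} By \eqref{b2}, $e^aB\lesssim1+h'$. Always $h'\lesssim h+r$, so far sites are
harmless. There are at most $C(1+r)^{d/2+d\eps}$ other sites, and they satisfy
$1+h'\lesssim(1+h)(1+r)^{1/2+\eps}$. By \eqref{pp},
\[
U\lesssim(1+h)^{3p}(1+r)^{d/2-dp/2+C\eps}=(1+h)^{3p}(1+r)^{-d\gamma/2+C\eps}.
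\]

\emph{Case $t>n/4$.} Now $r\ge n/8$. Put $j=n-t$. Far sites contribute less than any power of $n^{-1}$.
By Hoeffding's inequality for $B$, so do the sites with $h'>n^\eps\sqrt j$. At most
$Cn^{(d-1)/2+C\eps}\sqrt j$ sites remain. For these, \eqref{b2} gives
$B\lesssim(1+h')(\log n)^2j^{-3/2}$. With \eqref{pp},
\[
U\lesssim n^{(d-1)/2+C\eps}\sqrt j\,\Big((1+h)\,n^{-1-d/2}\,n^{3/2}\,j^{-1/2}\Big)^p
=(1+h)^p\,n^{-(d-1)\gamma/2+C\eps}\,j^{-\gamma/2}.
\]
The sum over $j\le n$ is at most $C(1+h)^pn^{1-d\gamma/2+C\eps}$.

Choose $\eps>0$ and $\delta\in(0,1/2)$ with $d\gamma/2-C\eps\ge1+\delta$. Insert both cases into
\eqref{col} and use \eqref{nu}. The left side of \eqref{s3} is then at most
\[
C\sum_s(1+s)^{-3/2}\Big(n^{-\delta}+\sum_{t\ge\max(s,k)}(1+t-s)^{-1-\delta}\Big)
\lesssim n^{-\delta}+(1+k)^{-\delta}.\qedhere
\]
\end{proof}

Fix $L\ge1$. Two winners belong to the same \emph{cluster} if they have the same ancestor in generation
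$n-L$. Let $\Xi$ be the number of clusters.

\begin{proposition}\label{poisson}
There are constants $c_{b,L}\in[0,\infty)$, not depending on $(y_n)$, such that for all $k\ge1$,
\[
\limsup_nE\Big|P(\Xi=0\mid\cF_k)-\exp(-c_{b,L}\,\omega D_k^b)\Big|
\le C(b,A_0)\big(k^{-\delta}+L^{-1/2}\big).
\]
\end{proposition}

\begin{proof}
\emph{The conditional mean.} Consider a particle of generation $n-L$ with an admissible line and with
$V=a+h$. Then $h\in\theta(\Z-vL)$ and $h\ge-b$. The probability $\varpi(h)$ that it has a winning
descendant depends on $h,b,L,\varphi$, but not on $n$ or $y_n$. It vanishes for all but finitely many
$h$. By \eqref{mto} and \eqref{b3},
\begin{equation}\label{mean}
\bar\Xi:=E[\Xi\mid\cF_k]=(c_{b,L}+o(1))\,\omega D_k^b,\qquad
c_{b,L}=C_*\sum_h\bar R(h+b)\,e^h\varpi(h).
\end{equation}

\emph{A coupling.} Under $\hP$, let $\Gamma$ be the union of $\{(t,S_t):k\le t<n\}$ and the cone
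\[
\{(t,x):\ n-L\le t\le n,\ |x-S_{n-L}|\le t-n+L\}.
\]
At the sites of $\Gamma$, resample the environment from its unbiased law, and resample all uniform
variables and marks. Starting from the same generation $k$, run an ordinary BRWRE with the resulting
variables. We call it the \emph{second system}, and write $\Xi'$ for its number of clusters.

Let $\mathfrak c\ge1$ be the size of the cluster of the spine in the first system. It is determined by
the spine and the original variables in the cone. Given $\cF_k$, $S$ and $\mathfrak c$, the second system
therefore has law $P(\,\cdot\mid\cF_k)$. Hence, for any bounded $\cF_k$-measurable function $g$ on the
integers,
\[
E[\Xi\,g(\Xi)]=\hP[g(\Xi)/\mathfrak c],\qquad
E[\bar\Xi\,g(\Xi+1)]=\hP\big[E[g(\Xi+1)\mid\cF_k]/\mathfrak c\big]=\hP[g(\Xi'+1)/\mathfrak c].
\]
The Stein--Chen equation $\bar\Xi g(j+1)-jg(j)=\one_{\{j=0\}}-e^{-\bar\Xi}$ has a solution with
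$|g|\le1$ \cite[Lemma 1.1.1]{BHJ}. Multiplying it by the sign of $P(\Xi=0\mid\cF_k)-e^{-\bar\Xi}$, we get
\begin{equation}\label{sc}
E\big|P(\Xi=0\mid\cF_k)-e^{-\bar\Xi}\big|\le2\,\hP(\Xi\ne\Xi'+1).
\end{equation}

\emph{The error.} Winners whose lines avoid $\Gamma$ are the same in both systems, and none of them lies
in the cluster of the spine. So $\Xi=\Xi'+1$ unless one of the following occurs.

(1) In the first system, a winner outside the cluster of the spine visits $(t,S_t)$ for some
$k\le t<n$. Then $N_s\ge1$ for some $n/8<s\le n-L$, or $N_{s,t'}\ge1$ for some $s\le n/8$ and $t'\ge k$.
By Proposition \ref{sib}, this event has $\hP$-measure at most $C(k^{-\delta}+L^{-1/2})+o(1)$.

(2) In the second system, a winner visits $(t,S_t)$ for some $k\le t<n$. It descends from a sibling of
the spine in a generation $s\le k$, or from the spine particle of generation $k$. The proof of
\eqref{col} applies to these ancestors, with the spine weights from time $k$ on now unbiased. Unbiased
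weights are stochastically smaller than biased ones, and $W^+$ is increasing in the weights. So the
right side of \eqref{col} is still an upper bound, and this event has measure at most
$Ck^{-\delta}+o(1)$.

(3) In one of the systems, a winner enters the cone without visiting any $(t,S_t)$, $k\le t<n$. Its
ancestor in generation $n-L$ belongs to both systems, has an admissible line, and lies within distance
$2L$ of $S_{n-L}$. On $\cA$ we have $V_{n-L}\le a+CL$. By \eqref{mto} and \eqref{pp}, given $\cF_k$ and
$S$, the expected number of such particles in the second system is at most
\[
C(k,L)\,e^a(\log n)\,n^{-1-d/2+\eps}=o(1).
\]

Combining these bounds with \eqref{mean} and \eqref{sc} proves the proposition.
\end{proof}

\subsection{Proof of the result}

\emph{Positivity of $D$.} Choose $i$ with $\varphi(i)>0$ and $b\ge\max(1,\theta i)$. Let $N$ be the number
of winners. By \eqref{mto} and \eqref{b3}, $E[N]\ge c$ for large $n$. By Proposition \ref{sib},
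\[
E[N^p]=\hP[N^\gamma]\le\hP[1]+\sum_s\hP[N_s^\gamma]\le C .
\]
H\"older's inequality gives
\begin{equation}\label{pz}
\liminf_nP(N>0)>0 .
\end{equation}
If $D=0$ a.s., then $D^b=0$ a.s. Proposition \ref{poisson}, with $k\to\infty$ and then $L\to\infty$, would
give $P(N=0)\to1$. So $D>0$ a.s., by Proposition \ref{der}.

\emph{The annealed limit.} Let $I_n$ be the indicator that no particle of generation $n$ is marked. Apply
Propositions \ref{barrier} and \ref{poisson}, let $k\to\infty$, and recall that $D^b=D$ on $E_b$. For every
event $\mathcal E\in\bigcup_j\cF_j$ we obtain
\begin{equation}\label{ann}
\limsup_n\big|E[I_n-e^{-c_{b,L}\omega D};\mathcal E]\big|
\le2e^{-b}+Ce^{A_0}b^3e^{-b/4}+C(b,A_0)L^{-1/2}.
\end{equation}
We may take $C(b,A_0)$ nondecreasing in $A_0$. Choose $L(b)$ with $C(b,b)L(b)^{-1/2}\le1/b$. For
$L=L(b)$, the right side of \eqref{ann} tends to $0$ as $b\to\infty$, whatever $A_0$ is.

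Take a subsequence along which $\omega\to\omega_0$ and $E[I_n]$ converges. Then
$E[\exp(-c_{b,L(b)}\omega_0D)]$ converges as $b\to\infty$. Since $0<D<\infty$, the map
$c\mapsto E[e^{-c\omega_0D}]$ is a homeomorphism from $[0,\infty]$ onto $[0,1]$. Thus $c_{b,L(b)}$ tends to a
limit $c_\varphi\in[0,\infty]$, which does not depend on $(y_n)$. By \eqref{ann} and approximation,
\begin{equation}\label{stable}
E\big[(I_n-e^{-c_\varphi\omega D})H\big]\to0\qquad\text{for every bounded random variable $H$,}
\end{equation}
measurable with respect to the environment and the unmarked system. By \eqref{pz}, $c_\varphi>0$.
Proposition \ref{barrier}, with $b$ large and then $\sup_n\omega$ small, shows that $E[I_n]$ can be kept
close to $1$. So $c_\varphi<\infty$.

\emph{The quenched limit.} Let $\pi_n=E^q[I_n]$ and $\rho_n=E^q[e^{-c_\varphi\omega D}]$. We must show
that $\pi_n-\rho_n\to0$ in probability. Passing to subsequences, we may assume that $\omega$ converges,
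so that $\rho_n$ converges in $L^1$. Choose $j\ge2$ with $\bar q(j)>0$. By \eqref{stable},
\[
Q[(\pi_n-\rho_n)\rho_n^{j-1}]\to0 .
\]
Now apply \eqref{stable} at time $n+1$ and level $y_n+1$, on the event that the first particle jumps to
$(1,0,\dots,0)$ and has $j$ children. Given the environment, these children found independent systems
with the same law. Since $\mu_{n+1}-\mu_n\to v$, this yields $Q[\pi_n^j-\rho_n^j]\to0$. Finally,
\[
x^j-y^j-jy^{j-1}(x-y)\ge|x-y|^j\qquad\text{for }x,y\in[0,1].
\]
Hence $Q|\pi_n-\rho_n|^j\to0$, which proves \eqref{main}. The assertions about $M_n$ follow by taking
$\varphi=\one_{[0,\infty)}$. \qed

\section{Proof of Theorem \ref{strong}}

Suppose that for some $w$ and $C_0$,
\begin{equation}\label{tight}
P(|M_t-wt|>C_0\log t)\le1/10\qquad\text{for all }t\ge2 .
\end{equation}
By \eqref{mto}, $P^q(M_t\ge y)\le e^{\theta(vt-y)}W_t$. Since $\mathfrak f<0$, this forces $w<v$. We derive a
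contradiction by showing that $w\ge v$. We often restart the system, or the polymer, from one site at
a stopping time. The environment after that time is independent of the past.

\subsection{Preparation}

\begin{lemma}\label{expo}
There is $\alpha>0$ with $\sup_tE[e^{\alpha(M_t-wt)}]<\infty$.
\end{lemma}

\begin{proof}
Let $\eps=1/(8C_0)$. It suffices to show that $P(M_t\ge wt+u)\le e^{-\eps u}$ for all $t\ge1$ and $u>0$.
Suppose that this fails at $(t_0,u_0)$.

Let $n$ be large, $j=\lceil4C_0\log n/u_0\rceil$ and $\ell=jt_0$. Restarting $j$ times from a leading
particle gives
\[
P(M_\ell\ge w\ell+4C_0\log n)\ge cn^{-1/2}.
\]
Consider the times $t=\ell,2\ell,\dots$ with $t+\ell\le n/2$. Their number is of order $n/\log n$. By
\eqref{tight} and Markov's inequality, with probability at least $4/5$, at least half of them satisfy
$M_t\ge wt-C_0\log n$. At each such time, the conditional probability that
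$M_{t+\ell}\ge w(t+\ell)+3C_0\log n$ is at least $cn^{-1/2}$. So with probability at least $4/5-o(1)$, this
happens at some time before $n/2$. Restarting at the first such time and using \eqref{tight}, we get
$P(M_n\ge wn+2C_0\log n)\ge1/2$ for large $n$. This contradicts \eqref{tight}.
\end{proof}

Let $\mathcal X_t$ be the set of sites reachable at time $t$, and let $Z_t(x)$ be the quenched mean
number of particles at $(t,x)$. On $\mathcal X_t$ we have $(2d)^{-t}\le Z_t(x)\le K^t$. For
$0\le p\le1$ put
\[
H_t(p)=\sum_{x\in\mathcal X_t}Q[Z_t(x)^p]\,e^{\alpha(x_1-wt)} .
\]
As $(\sum z_i)^p\le\sum z_i^p$, this is submultiplicative in $t$. The next lemma uses the classical
formula for the survival rate of a branching process in random environment; compare \cite{De}.

\begin{lemma}\label{bpre}
There is $p_1\in(0,1]$ with $\lim_t\frac1t\log H_t(p_1)\le0$.
\end{lemma}

\begin{proof}
Fix $L$, and let $x^1,x^2,\dots$ be i.i.d.\ uniform in $\mathcal X_L$, independent of the system. Keep
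only the particles whose line is at $x^1+\dots+x^i$ at each time $iL$. They form a branching process in
an i.i.d.\ environment. Its offspring numbers are at most $K^L$, and its successive means $A_i$ are
copies of $Z_L(x^i)$. Let $\Sigma_i=\sum_{l\le i}\log A_l$. By the second moment inequality, the
conditional probability of surviving $j$ generations is at least
$\frac c{j+1}\exp(\min_{0\le i\le j}\Sigma_i)$, with $c=c(L)$. So Lemma \ref{expo} gives
\[
E\Big[\exp\Big(\min_{0\le i\le j}\Sigma_i\Big)\prod_{i\le j}e^{\alpha(x^i_1-wL)}\Big]\le C(j+1).
\]

Let $p$ minimize $g(p)=H_L(p)/|\mathcal X_L|$ on $[0,1]$. Tilt the law of each pair $(x^i,A_i)$ by
$A_i^pe^{\alpha(x^i_1-wL)}/g(p)$. The left side becomes
\[
g(p)^j\,\tilde E\Big[\exp\Big(\min_{0\le i\le j}\Sigma_i-p\Sigma_j\Big)\Big].
\]
The tilted drift of $\Sigma$ is $g'(p)/g(p)$. It is nonnegative if $p=0$, zero if $0<p<1$, and
nonpositive if $p=1$. In each case, the exponent is $o(j)$ in probability. Hence $g(p)\le1$, that is,
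$\min_pH_L(p)\le(2L+1)^d$.

The function $p\mapsto\lim_t\frac1t\log H_t(p)=\inf_t\frac1t\log H_t(p)$ is Lipschitz. Letting
$L\to\infty$ shows that it is nonpositive at some $p_1\in[0,1]$. At $p=0$ it equals $\alpha(1-w)>0$, so
$p_1>0$.
\end{proof}

\subsection{Proof of the result}

Put $s=\alpha/p_1$ and
\[
Y_t(x)=Z_t(x)e^{s(x_1-wt)},\qquad Y_t=\sum_xY_t(x),\qquad
G_t(p)=\sum_{x\in\mathcal X_t}Q[Y_t(x)^p].
\]
For $p\in[0,1]$, $G_t(p)$ is submultiplicative in $t$. The function
$\Phi(p)=\lim_t\frac1t\log G_t(p)$ is convex and Lipschitz, with $\Phi(0)=0$ and $\Phi(p_1)\le0$.

Markov's inequality gives $P^q(M_t\ge wt-C_0\log t)\le t^{sC_0}Y_t$. By \eqref{tight}, it follows that
\[
G_t(p)\ge Q[Y_t^p]\ge Q[\min(1,Y_t)]\ge\tfrac9{10}\,t^{-sC_0}.
\]
So $\Phi\ge0$, and submultiplicativity gives
\begin{equation}\label{G1}
G_t(p)\ge1\qquad\text{for all }t\ge1,\ p\in[0,1].
\end{equation}
Thus the zero set of $\Phi$ is an interval $[0,p_0]$, with $p_0\ge p_1>0$. If $p_0=1$, then
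$0=\Phi(1)=\psi(s)-sw$, so $w\ge v$, as required. Suppose that $p_0<1$. We first record three facts.

(i) \emph{For $p\le p_0$, $Q[Y_t^p]\le1$.} By concavity of $z\mapsto z^p$, this sequence is
supermultiplicative, and its exponential rate is at most $\Phi(p)=0$.

(ii) \emph{For $u>0$, $Q(\sup_{t,x}Y_t(x)\ge e^u)\le e^{-p_0u}$.} Otherwise, the level $e^u$ is reached
before some time $T$ with a probability $\pi>e^{-p_0u}$. Restarting $j$ times gives
$\sum_{t\le jT}G_t(p_0)\ge(\pi e^{p_0u})^j$, which contradicts $\Phi(p_0)=0$.

(iii) \emph{For $p_2\in(p_0,1]$ there are $c,C$ such that, for all $u>0$,}
\[
Q\big(Y_t(x)\ge e^u\text{ for some $x$ and some }t\le C(1+u)\big)\ge ce^{-p_2u}.
\]
Indeed, suppose that $Q(\max_xY_L(x)\ge e^u)<e^{-p_2u}$ for all $L\ge1$ and $u>0$. Since
$Y_L(x)\le e^{CL}$, the quantity $G_L(p_2)$ would then grow at most polynomially, whereas $\Phi(p_2)>0$.
So the reverse inequality holds for one pair $(L,u_1)$. Restart $\lceil u/u_1\rceil$ times.

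Now let $\eps>0$ be small and $T$ large, and set
\[
p=p_0-\eps,\qquad p_2=p_0+\eps^2,\qquad U=(3d/\eps)\log T .
\]
Let $\tau$ be the first time at which $\max_xY_t(x)\ge e^U$. One step multiplies this maximum by at most
a constant, so $\max_xY_\tau(x)\le Ce^U$. For $t\le T$, decomposing at time $\tau$ and using (i) and (ii),
\[
Q\Big[\sum_xY_t(x)^p;\ \tau\le t\Big]\le(2T+1)^{2d}\,(Ce^U)^p\,e^{-p_0U}\le CT^{-d}.
\]
Call $x$ \emph{good} at time $t$ if $Y_t(x)\ge T^{-2d/p}$. The other sites contribute at most $CT^{-d}$
to $G_t(p)$. So \eqref{G1} yields
\begin{equation}\label{trunc}
Q\Big[\sum_{x\text{ good}}Y_t(x)^{p_2};\ \tau>t\Big]\ge\tfrac12\,T^{-2d(p_2-p)/p}.
\end{equation}

By (iii), there is an integer $\ell\le C_\eps\log T$ with the following property. On $\{\tau>t\}$, the
polymer restarted from a good site $x$ reaches the level $e^{2U}$ by time $t+\ell$ with conditional
probability at least
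\[
r_x=c\,Y_t(x)^{p_2}e^{-2p_2U}.
\]
Here $\sum_xr_x\le(2T+1)^de^{-p_2U}\le1$. These attempts are independent for sites in the same residue
class modulo $2\ell+1$. Using the class with the largest sum, we find that some attempt succeeds with
conditional probability at least $\frac12(2\ell+1)^{-d}\sum_{x\text{ good}}r_x$.

A success implies $\tau\le t+\ell$. So the events ``$\tau>t$ and an attempt from time $t$ succeeds'' are
disjoint for $t=\ell,2\ell,\dots\le T$. By (ii) and \eqref{trunc},
\[
e^{-2p_0U}\ge c\,T\,\ell^{-d-1}\,e^{-2p_2U}\,T^{-2d(p_2-p)/p}.
\]
Equivalently,
\[
T^{\,1-6d\eps-2d(\eps+\eps^2)/(p_0-\eps)}\le C_\eps(\log T)^{d+1}.
\]
For small $\eps$, this fails as $T\to\infty$. Hence $p_0=1$ and $w\ge v$, which is the desired
contradiction. \qed

\end{document}
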